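# One switching suffices: a short proof of rigidity and edge universality for random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang, McKenzie and Yau proved that random regular graphs of fixed degree have optimally rigid eigenvalues and Tracy–Widom extreme eigenvalues, so that about 69% of them are Ramanujan. We give a short proof at full strength, including the polynomial rate. As in the original proof, the starting point is the earlier weak local law of Huang and Yau. We apply a single two-edge switching to the non-backtracking resolvent, and then make a monotone comparison with the GOE.

## 1. Introduction

Fix $d\ge3$ and put $q=d-1$, $\mathcal A=dq/(d-2)^2$. Let $A$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $N$ vertices. Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $H=A/\sqrt q$. The Kesten–McKay density and its quantiles are
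$$\varrho_d(x)=\Big(1+\frac1q-\frac{x^2}d\Big)^{-1}\frac{\sqrt{(4-x^2)_+}}{2\pi},\qquad \int_{\gamma_i}^2\varrho_d=\frac{i-1}N .$$
Shifting the index of $\gamma_i$ by $O(1)$ does not affect the theorem. For $1\le i<N$ put
$$\xi_i^+=(\mathcal AN)^{2/3}(\lambda_{i+1}-2),\qquad \xi_i^-=(\mathcal AN)^{2/3}(-\lambda_{N+1-i}-2).$$
Let $\mu_1\ge\dots\ge\mu_N$ be the GOE eigenvalues. For $s\in\mathbb R^k$ put
$$\mathsf F_N(s)=\mathbb P\big(N^{2/3}(\mu_i-2)\ge s_i\text{ for }i\le k\big).$$

**Theorem.** Let $\omega_d\ge1$ be the integer of [HY, Definition 2.6].

**(a)** For every $\mathfrak a>0$ and large $N$, with probability at least $1-N^{-(1-\mathfrak a)\omega_d}$,
$$|\lambda_i-\gamma_i|\le N^{-2/3+\mathfrak a}\min(i,N+1-i)^{-1/3}\qquad(2\le i\le N).$$

**(b)** There is $\mathfrak a>0$ such that for each fixed $k$, uniformly in $s,s'\in\mathbb R^k$,
$$\mathbb P\big(\xi_i^+\ge s_i\text{ and }\xi_i^-\ge s_i'\text{ for }i\le k\big)=\mathsf F_N(s)\,\mathsf F_N(s')+O(N^{-\mathfrak a}).$$

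In particular, the probability that the graph is Ramanujan, meaning $\max(\lambda_2,|\lambda_N|)\le2$, tends to $\mathrm{TW}_1((-\infty,0])^2\approx0.69$.

### Previous work

Friedman [F] proved $\lambda_2\le2+o(1)$; see also Bordenave [Bo]. Huang and Yau [HY], building on [BHY], proved a local law with a small polynomial error. For growing degree, edge universality was proved in [BHKY, He, HY2] by switching expansions that use the largeness of $d$.

The theorem is due to Huang, McKenzie and Yau [HMY, Theorems 1.1 and 1.2, Corollary 1.3]. They state the rate for each edge separately and indicate independence in remarks. Their proof, explained in the notes [HY3], has two parts.

1. They derive loop equations by resampling the polynomially many boundary edges of a ball. The errors are expanded by further resamplings, indexed by forests.
2. They do this for the whole flow $H+\sqrt t\,\mathrm{GOE}$, and conclude from edge universality of Dyson Brownian motion [LY].

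Bourgade and Huang [BH] simplified the second part. They show that the loop equations characterize the Airy process, by solving deformed Calogero–Moser–Sutherland systems. Their criterion takes approximate loop equations as its hypothesis and gives no rate.

Bulk universality for fixed $d$ was proved recently in [O, HHW]. The proof in [HHW] also uses single switchings, combined with Gaussian limits of eigenvectors, and passes from loop equations to integration by parts.

### What is new

Both parts of the proof are replaced.

* **A different resolvent (§2).** Near a typical edge, all relevant entries of the non-backtracking resolvent are small, including the diagonal ones. One switching is therefore a small perturbation even for $d=3$, and a second-order expansion suffices.
* **A variance bound in place of the iteration (§3).** One mean-square estimate controls all higher-order terms. The resulting identity gives both rigidity (§4) and the loop equations (§5).
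* **A monotone comparison (§6).** Approximate integration by parts and rigidity imply (b) directly. No Gaussian component is added to $H$, and no universality or characterization theorem is cited. The argument also proves independence of the two edges, with a rate.

Several tools are borrowed: the Ihara–Bass identity [Ba], recursive moment estimates [LS], smoothed eigenvalues [LLM], regularized local log-gases [BEY], and the generator form of Stein's method [B, MG].

### Cited results

For $z\notin\mathbb R$ let $u$ be the root of $qu+1/u=\sqrt q\,z$ with $|u|<q^{-1/2}$. Put
$$\sigma=\sqrt{z^2-4}=\frac{1-qu^2}{\sqrt q\,u},\qquad m_d=\int\frac{\varrho_d(x)\,dx}{x-z}=-\frac{\sqrt q\,u}{1-u^2},\qquad \eta=\operatorname{Im}z .$$
For bounded $z$ with $\eta>0$ we have $\eta\lesssim|\sigma|^2$ and $\operatorname{Im}m_d\lesssim|\sigma|$. If also $|\operatorname{Re}z|\ge2$, then $\operatorname{Im}m_d\lesssim\eta/|\sigma|$.

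An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-C})$ for every $C$.

Fix a sufficiently small $\mathfrak c\le1/30$. Put $R=\lfloor(\mathfrak c/4)\log_qN\rfloor$ and $\ell=(\log N)^{300}$. Let $\Omega$ be the set of $d$-regular graphs in which every induced $R$-ball has at most $\omega_d$ independent cycles, and at most $N^{\mathfrak c}$ vertices have an $R$-ball that is not a tree.

**Input A (weak local law [HY, Propositions 2.1 and 2.12, Theorem 4.2]).** *We have $\mathbb P(\Omega^c)=O(N^{-(1-\mathfrak c)\omega_d})$. For each $\tau>0$ there is $\mathfrak b>0$ such that the following hold w.o.p. under the uniform measure on $\Omega$.*

* *All entries of $(H-z)^{-1}$ are $O(1)$ for $\eta\ge\ell/N$.*
* *Let $\eta\ge N^{-1+\tau}$, and let the $R$-balls of $v,w$ be trees. Up to $O(N^{-\mathfrak b})$, the entry $(H-z)^{-1}_{vw}$ equals $m_d$ if $v=w$, equals $um_d$ if $v,w$ are adjacent, and equals $0$ if $\operatorname{dist}(v,w)>R$.*

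These are special cases of the tree approximation in [HY], which is also the input of [HMY]. Any positive $\mathfrak b$ will do. The first bound, at $\eta=\ell/N$, shows that unit eigenvectors have squared entries $O(\ell/N)$.

**Input B (GOE).** *The eigenvalue density is proportional to $\prod_{i<j}|\mu_i-\mu_j|\,e^{-N\sum\mu_i^2/4}$. The bound in (a), with semicircle quantiles, holds w.o.p. [EYY]. Each $N^{2/3}(\mu_i-2)$ has a nondegenerate limit law, which is $\mathrm{TW}_1$ for $i=1$ [TW, RRV].*

### Conventions

We condition on $\Omega$ throughout. All random variables below are polynomially bounded. Inside expectations we therefore use estimates that hold w.o.p., and omit additive errors smaller than every power of $N$.

We write $X\prec Y$ if, for every $c>0$, w.o.p. $|X|\le N^cY$ simultaneously for all values of the parameters. Bounds on all moments imply such bounds, by Markov's inequality and a polynomially fine net in $z$.

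Fix $0<\tau\le1/10$. Let $\varepsilon=N^{-\mathfrak b}$, where we may assume $\mathfrak b\le\tau/2$. Put
$$\theta=N^{-1+2\mathfrak c},\qquad \mathbf D=\{z:|\operatorname{Re}z|\le d,\ N^{-1+\tau}\le\eta\le1\}.$$
Let $\Pi$ be the projection orthogonal to the constant vector, in any dimension. Define
$$G=\Pi(H-z)^{-1},\quad m=\frac{\operatorname{tr}G}N,\quad \Delta=m-m_d,\quad P=\Delta^2+\mathcal A\sigma\Delta,\quad \Phi=\frac{\ell\operatorname{Im}m}{N\eta}+\theta .$$
The projection changes entries by $O(1/(N\eta))$. So Input A applies to $G$ on $\mathbf D$, and gives $|\Delta|+\Phi\lesssim\varepsilon$. In §§2–3 we take $z\in\mathbf D$.

## 2. The non-backtracking resolvent

Attach $d$ half-edges to each vertex, $n=Nd$ in all. We realize the graph by a matching $x\mapsto\bar x$ of half-edges, uniform among those that give a graph in $\Omega$. Each graph arises from the same number of matchings. Brackets $\langle\cdot\rangle$ denote the average over all half-edges $x$, or over all pairs $(x,y)$.

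Let $M$ be the permutation matrix of the matching. Let $Q$ be the $N\times n$ incidence matrix of vertices and half-edges, and put $J=Q^{\mathsf T}Q-1$. Then
$$A=QMQ^{\mathsf T},\qquad QQ^{\mathsf T}=d,\qquad J^2=(q-1)J+q,\qquad J^{-1}=Q^{\mathsf T}Q/q-1 .$$
Our main object is
$$T=\Pi\big((uJ)^{-1}-M\big)^{-1}.$$
Up to the projection, its power series in $u$ counts non-backtracking walks. It is symmetric, and its rows sum to zero.

We have $(uJ)^{-1}-M=u^{-1}\big(Q^{\mathsf T}Q/q-(1+uM)\big)$ and $(1+uM)^{-1}=(1-uM)/(1-u^2)$. The Woodbury formula gives a form of the Ihara–Bass identity:
$$T=-\frac{q^{-1/2}\Psi^{\mathsf T}G\Psi+u\Pi(1-uM)}{1-u^2},\qquad \Psi=Q(1-uM).\tag{1}$$
By (1), Input A, the identity $\sum_w|G_{vw}|^2=\operatorname{Im}G_{vv}/\eta$ and the eigenvector bound, w.o.p.
$$\max_{x,y}|T_{xy}|\lesssim1,\qquad \|T\|\lesssim\frac1\eta,\qquad \max_x\frac1n\sum_y|T_{xy}|^2\lesssim\Phi.\tag{2}$$

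Put $\alpha=(d-2)/(d\sqrt q)$, so that $\alpha^2\mathcal A=1/d$. Define
$$a=\langle T_{xx}\rangle,\qquad b=\langle T_{x\bar x}\rangle,\qquad U=\langle|T_{xx}|^2+|T_{x\bar x}|^2\rangle .$$

**Lemma 1.** *(i) The quantity $\operatorname{tr}T+n\alpha m$ does not depend on $M$, and*
$$a=-\alpha\Delta+O(1/N),\qquad b=-\sigma\Delta/d+O(1/N).$$
*In particular $a^2-b=\alpha^2P+O(1/N)$ w.o.p.*

*(ii) There are bounded deterministic real numbers $c_1,c_2$ such that*
$$U\le\langle h_{x\bar x}\rangle+O(N^{-2}),\qquad\text{where } h_{xy}=c_1\operatorname{Re}(T_{xx}\overline{T_{yy}})+c_2|T_{xy}|^2 .$$

*Proof.* We have
$$\Psi\Psi^{\mathsf T}=d(1+u^2)-2uA=(d-2)(1-u^2)-2u\sqrt q\,(H-z).$$
Taking the trace in (1) gives the first assertion and the formula for $a$.

Let $\mathbf a_x=T_{xx}$, $\mathbf b_x=T_{x\bar x}$ and $T^\circ=MTM$. From $T=uJ\Pi+uJMT=uJ\Pi+uTMJ$ we get
$$MT=uMJ\Pi+uT^\circ J,\qquad T=uJ\Pi+u^2JMJ\Pi+u^2JT^\circ J .$$
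The graph has no loops, so $J$, $MJ$ and $JMJ$ have zero diagonal. Write $y\sim x$ if $J_{xy}=1$. Up to $O(1/N)$,
$$\mathbf b_x=u\sum_{y\sim x}T^\circ_{xy},\qquad \mathbf a_x=u^2\sum_{y,y'\sim x}T^\circ_{yy'} .$$
Separating the terms $y=y'$ gives, entrywise,
$$\mathbf a=u^2JM\mathbf a+\mathbf r,\qquad \mathbf r=u(J-1)\mathbf b+O(1/N).$$
Averaging gives $(1-qu^2)a=u(q-1)b+O(1/N)$, which completes (i).

For (ii), use the inner product $(f,g)=\langle\overline{f_x}g_x\rangle$ and its norm. Since $J^2=(q-1)J+q$,
$$\|\mathbf a-\mathbf r\|^2=|u|^4\|JM\mathbf a\|^2=q|u|^4\|\mathbf a\|^2+(q-1)\operatorname{Re}\big[\bar u^2(M\mathbf a,\mathbf a-\mathbf r)\big].$$
Here $q|u|^4\le1/2$, and $(M\mathbf a,\mathbf a)$ is real. Hence
$$\tfrac14\|\mathbf a\|^2\le(q-1)\operatorname{Re}(u^2)\,(M\mathbf a,\mathbf a)+C\|\mathbf r\|^2 .$$
Finally, $\|\mathbf r\|\lesssim\|\mathbf b\|+1/N$. ∎

## 3. One switching

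Call $(x,y)$ *admissible* if the half-edges $V=(x,\bar x,y,\bar y)$ are distinct, and replacing the pairs $x\bar x,\ y\bar y$ by $xy,\ \bar x\bar y$ gives a graph in $\Omega$. Let $\tilde M$ be the new matching in that case, and let $\tilde M=M$ otherwise. A tilde denotes evaluation at $\tilde M$. Bars on half-edges always refer to $M$.

The measure is uniform and each matching has at most $n^2$ neighbours. So w.o.p. the entries of $\tilde T$ are $O(1)$ for all $(x,y)$ at once.

Call $x$ *good* if every vertex within distance $R$ of its edge has a tree as its $R$-ball. Call $(x,y)$ *good* if $x,y$ are good and their edges are at distance more than $2R$. The fraction of pairs that are not good is $O((N^{\mathfrak c}q^R+q^{2R})/N)=O(\theta)$.

Let $\zeta=\zeta(x,y)$ be the largest modulus of an entry of the $4\times4$ matrix $T|_V$.

**Lemma 2.** *Good pairs are admissible. W.o.p., $|T_{xx}|+|T_{x\bar x}|\lesssim\varepsilon$ for good $x$, and $\zeta\lesssim\varepsilon$ for good pairs.*

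*Proof.* Delete the two edges. In the remaining graph their four endpoints are at mutual distances more than $2R$. So the switched graph is simple.

A vertex at distance more than $R$ from all four endpoints keeps its $R$-ball. Suppose $v$ is at distance $j\le R$ from an endpoint $v_1$, whose new neighbour is $v_2$. The new ball of $v$ consists of the balls $B_R(v)$ and $B_{R-j-1}(v_2)$ of the remaining graph, the second being empty if $j=R$. These are disjoint trees joined only by $v_1v_2$. So the new ball is a tree, and the switched graph lies in $\Omega$.

If $x$ is at $v$ and $\bar x$ is at $w$, column $x$ of $\Psi$ is $e_v-ue_w$. For good $x$, Input A gives
$$(\Psi^{\mathsf T}G\Psi)_{xx}=-\sqrt q\,u+O(\varepsilon),\qquad (\Psi^{\mathsf T}G\Psi)_{x\bar x}=\sqrt q\,u^2+O(\varepsilon).$$
These main terms cancel exactly in (1). Entries between the two edges of a good pair are $O(\varepsilon)$ by Input A. ∎

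By (2) and Lemma 2,
$$\langle\zeta^2\rangle\lesssim U+\Phi,\qquad \langle\zeta^3\rangle\lesssim\varepsilon(U+\Phi)+\theta.\tag{3}$$

Let $D=\tilde M-M$. The resolvent identity reads
$$\tilde T=T+T\Theta T,\qquad \Theta=D+D\tilde TD .$$
The matrix $\Theta$ is bounded and supported on $V\times V$. Hence $\tilde T|_V=O(\zeta)$, and
$$\Theta=D+O(\zeta),\qquad \tilde T|_V=(T+TDT)|_V+O(\zeta^3).\tag{4}$$
Lemma 1(i) and (2) give
$$\tilde m-m=-\frac{\operatorname{tr}(\Theta T^2)}{n\alpha}=O(\Phi),\qquad \tilde U-U=O(\Phi).\tag{5}$$
For the last bound, use $|\tilde T_{ij}-T_{ij}|\lesssim\sum_{l\in V}(|T_{il}|^2+|T_{jl}|^2)$, and note that only four half-edges change partner.

The map $(M,x,y)\mapsto(\tilde M,x,\bar x)$ is an involution on admissible triples. So for any $F=F(M)$ and any array $h_{xy}(M)$ that is $O(1)$ w.o.p.,
$$\mathbb E\big[F\langle h_{x\bar x}\rangle\big]=\mathbb E\big\langle\tilde F\,\tilde h_{xy}\big\rangle+O(\theta\,\mathbb E|F|).\tag{6}$$
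We use (6) for just two arrays.

**Lemma 3 (variance bound).** *For each integer $p\ge2$, $\|U\|_{L^p}\lesssim\big\||\Delta|^2+\Phi\big\|_{L^p}$.*

*Proof.* Apply (6) with $h$ from Lemma 1(ii) and $F=U^{p-1}$. By (4), $\tilde h_{xy}=h_{xy}+O(\zeta^3)$ and $\tilde h_{xy}=O(\zeta^2)$. Since $x$ and $y$ are averaged independently,
$$\langle h_{xy}\rangle=c_1|a|^2+O(\Phi)=O(|\Delta|^2+\Phi).$$
By (5), $|\tilde F-F|\lesssim\Phi(U+\Phi)^{p-2}$. With (3) we obtain
$$\mathbb EU^p\lesssim\varepsilon\,\mathbb EU^p+\mathbb E\big[(|\Delta|^2+\Phi)(U+\Phi)^{p-1}\big].$$
Absorb the first term and apply Hölder's inequality. ∎

**Proposition 4 (main identity).** *Let $\mathcal R=b^2+n^{-2}\operatorname{tr}(T^2+TMTM)$. For every polynomially bounded $F(M)$,*
$$\Big|\mathbb E\Big[(\alpha^2P+\mathcal R)F+\big\langle T_{xy}(\tilde F-F)\big\rangle\Big]\Big|\lesssim\mathbb E\Big[\big(\varepsilon(U+\Phi)+\theta\big)|F|+(U+\Phi)\max_{x,y}|\tilde F-F|\Big].$$

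*Proof.* Equation (6) with $h=T$ gives
$$\mathbb E[bF]=\mathbb E\big[F\langle\tilde T_{xy}\rangle\big]+\mathbb E\big\langle\tilde T_{xy}(\tilde F-F)\big\rangle+O(\theta\,\mathbb E|F|).$$
For admissible pairs,
$$\begin{aligned}(TDT)_{xy}={}&T_{xx}T_{yy}+T_{x\bar x}T_{\bar yy}+T_{xy}^2+T_{x\bar y}T_{\bar xy}\\&-T_{xx}T_{\bar xy}-T_{x\bar x}T_{xy}-T_{xy}T_{\bar yy}-T_{x\bar y}T_{yy}.\end{aligned}$$
Averaged over all pairs, the first line equals $a^2+\mathcal R$. The second line and $T_{xy}$ itself average to zero, because the rows of $T$ sum to zero. By (3) and (4),
$$\langle\tilde T_{xy}\rangle=a^2+\mathcal R+O\big(\varepsilon(U+\Phi)+\theta\big).$$
In the term containing $\tilde F-F$, use $\tilde T_{xy}=T_{xy}+O(\zeta^2)$. Lemma 1(i) finishes the proof. ∎

## 4. Rigidity

We work in the domain $\mathbf S=\{z\in\mathbf D:N\eta|\sigma|\ge N^{2\tau}\}$, on which $|\sigma|\gtrsim N^{-1/3}$. Since $|\sigma|$ increases with $\eta$, each vertical section of $\mathbf S$ is an interval ending at $\eta=1$.

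Fix an integer $p\ge1$. We apply Proposition 4 to $F=P^{p-1}\bar P^p$, viewed as a function of $m$. Put
$$\Gamma=\Phi(|\sigma|+|\Delta|+\Phi)\lesssim\Phi,\qquad B=\Gamma(|P|+\Gamma)^{2p-2}.$$
By (5), $|\tilde P-P|\lesssim\Gamma$ and $|\tilde F-F|\lesssim B$.

**Lemma 5.** *W.o.p., $|\langle T_{xy}(\tilde F-F)\rangle|\lesssim\big(\frac1{N\eta}+\Phi\big)B$.*

*Proof.* For an array $k_{xy}$, let $\|k\|_*$ be the infimum of $\max_x|f_x|\cdot\max_y|g_y|$ over all representations $k_{xy}=\sum_jf_x(j)g_y(j)$. Here $|\cdot|$ is the Euclidean norm. Direct sums and tensor products show that $\|\cdot\|_*$ is subadditive, and submultiplicative for entrywise products. By Cauchy–Schwarz,
$$|\langle T_{xy}k_{xy}\rangle|\le\frac{\|T\|\,\|k\|_*}{n}\lesssim\frac{\|k\|_*}{N\eta}.$$

For good pairs, $\Theta=\sum_{j\ge0}D(T|_VD)^j$, where $D$ is now a fixed $4\times4$ matrix. Define $\Theta_0$ for all pairs by the same series, with two changes to $T|_V$. Delete the entries between the two edges, and delete the $2\times2$ block of any edge that is not good.

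Each remaining entry is $O(\varepsilon)$ and depends only on $x$ or only on $y$. So the entries of $\Theta_0$ have $*$-norm $O(1)$. By (2), the entries of $n^{-1}T^2|_V$ have $*$-norm $O(\Phi)$. Hence
$$k_{xy}:=-(n\alpha)^{-1}\operatorname{tr}\big(\Theta_0\,T^2|_V\big)\quad\text{satisfies}\quad\|k\|_*\lesssim\Phi .$$
It follows that $\|P(m+k)-P(m)\|_*\lesssim\Gamma$ and $\|F(m+k)-F(m)\|_*\lesssim B$. This contributes $O(B/(N\eta))$.

Let $\zeta_\times$ be the largest modulus of an entry of $T$ between the two edges, so that $\langle\zeta_\times^2\rangle\lesssim\Phi$. For good pairs, $\tilde m-m-k=O(\Phi\zeta_\times)$, and so $\tilde F-F(m+k)=O(B\zeta_\times)$. For other pairs this difference is $O(B)$. It therefore contributes $O(B\Phi)$. ∎

Let $X,Y,Z$ be the $L^{2p}$ norms of $P,\Delta^2,\Phi$ respectively. We have
$$|\mathcal R|\lesssim|\sigma\Delta|^2+\Phi\lesssim\varepsilon(|P|+|\Delta|^2)+\Phi,\qquad \frac{|\Delta|}{N\eta}\le|\Delta|^2+\frac{|\sigma|}{N\eta}.$$
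Proposition 4, Lemmas 3 and 5, and Hölder's inequality give
$$X^{2p}\lesssim(\varepsilon X+\varepsilon Y+Z)X^{2p-1}+Z\Big(Y+Z+\frac{|\sigma|}{N\eta}\Big)(X+Z)^{2p-2}.$$
Therefore
$$X\lesssim\varepsilon Y+Z+\sqrt{ZY}+\sqrt{Z|\sigma|/(N\eta)}.\tag{7}$$

**Choosing the root.** The definition of $P$ gives $Y\lesssim X+|\sigma|^2$. On $\mathbf S$ we have $Z\lesssim N^{-\tau}(Y+|\sigma|^2)$. So (7) gives $X\lesssim\varepsilon(X+|\sigma|^2)$, and hence $P\prec\varepsilon|\sigma|^2$.

Thus w.o.p., throughout $\mathbf S$, the ratio $\Delta/\sigma$ is within $o(1)$ of $0$ or of $-\mathcal A$. At $\eta=1$ it is near $0$. By continuity, $\Delta=o(|\sigma|)$ throughout $\mathbf S$.

**The optimal bound.** Now $|P|\asymp|\sigma\Delta|$ and $Y=o(X)$, so the terms containing $Y$ in (7) can be absorbed. For $\Xi=N\eta\|\Delta\|_{L^{2p}}$ we get
$$\Xi\lesssim Z'+\sqrt{Z'},\qquad Z':=\frac{N\eta Z}{|\sigma|}\le\frac{\ell\operatorname{Im}m_d+N\eta\theta}{|\sigma|}+\frac{\ell\,\Xi}{N\eta|\sigma|}.$$
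Solving for $\Xi$ gives, on $\mathbf S$,
$$N\eta\Delta\prec\Upsilon+\sqrt\Upsilon,\qquad \Upsilon=\frac1{|\sigma|}\Big(\operatorname{Im}m_d+N\eta\theta+\frac1{N\eta}\Big)\lesssim1+N\theta\sqrt\eta.\tag{8}$$

**No outliers.** Let $2+N^{-2/3+6\tau}\le|\operatorname{Re}z|\le d$ and $\eta=N^{-2/3}$. Then $z\in\mathbf S$, and both $\Upsilon$ and $N\eta\operatorname{Im}m_d$ are $O(N^{-\tau})$. By (8), $N\eta\operatorname{Im}m=o(1)$. A nontrivial eigenvalue at $\operatorname{Re}z$ would make this quantity at least $1$. So w.o.p.
$$\max(\lambda_2,|\lambda_N|)\le2+N^{-2/3+6\tau}.\tag{9}$$

**Counting.** At the lowest point of a vertical section of $\mathbf S$ we have $N\eta(|\Delta|+\operatorname{Im}m+\operatorname{Im}m_d)\lesssim N^{2\tau}$. The function $\eta(\operatorname{Im}m+\operatorname{Im}m_d)$ increases with $\eta$ and bounds $\eta^2|\partial_z\Delta|$. Integrating downwards gives $N\eta|\Delta|\lesssim N^{2\tau}$ below $\mathbf S$. Since $\tau$ is arbitrary,
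$$N\eta\Delta\prec1+N\theta\sqrt\eta\qquad(|\operatorname{Re}z|\le d,\ 0<\eta\le1).\tag{10}$$

Let $I\subset[-d,d]$ be an interval with $|I|\ge1/N$. Apply Cauchy's theorem to $\Delta$ on the rectangle $I\times[N^{-3},\min(|I|,1)]$. By (10), the top and the sides contribute $\prec(1+N\theta|I|^{1/2})/N$.

Along the bottom, $\frac N\pi\int\operatorname{Im}\Delta$ equals the left side of (11) below, up to an error. That error is of the order of $1$ plus the number of eigenvalues within $N^{-2}$ of $\partial I$. It is $\prec1$ by (10) at $\eta=N^{-2}$. Hence
$$\#\{i\ge2:\lambda_i\in I\}-N\int_I\varrho_d\prec1+N^{2\mathfrak c}|I|^{1/2}.\tag{11}$$

Take intervals ending at the bounds in (9), and use the square-root decay of $\varrho_d$ at $\pm2$. With $\hat\imath=\min(i,N+1-i)$, this gives
$$\lambda_i-\gamma_i\prec N^{-2/3}\,\hat\imath^{-1/3}\times\begin{cases}1,&\hat\imath\le N^{1/2},\\ N^{2\mathfrak c},&\text{otherwise.}\end{cases}\tag{12}$$
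In the first case only intervals with $|I|\lesssim N^{-1/3}$ are needed. Choosing $\mathfrak c\le\mathfrak a/3$ and adding $\mathbb P(\Omega^c)$ proves part (a). ∎

## 5. Integration by parts at the edge

From now on $\mathfrak c$ is fixed and $\tau=1/10$, which fixes $\varepsilon$. Let $K=\lfloor N^\kappa\rfloor$, with a small $\kappa>0$ to be chosen in §6. Exponents denoted $C$ do not depend on $\kappa$.

Write $\xi_i=\xi_i^+$, $\partial_i=\partial/\partial\xi_i$ and $c_N=-m_d(2)N(\mathcal AN)^{-2/3}$. For a vector field $v=(v_i(\xi))$ define
$$\mathcal Dv=\sum_i\partial_iv_i+\sum_{i<j}\frac{v_i-v_j}{\xi_i-\xi_j}-c_N\sum_iv_i .$$
For the fields used below, the quotient extends continuously to $\xi_i=\xi_j$.

Let $\Lambda\ge K$, and let $k_0$ be a large absolute constant.

* A real function is *$\Lambda$-smooth* if it is supported in $[-\Lambda,\Lambda]$ and its derivatives of orders $0,\dots,k_0$ are bounded by $\Lambda$.
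* A *$\Lambda$-observable* is a real function $F=\phi(X_1,\dots,X_r)$, with $r$ arbitrary. Each $X_j$ has the form $\sum_if_j(\xi_i^+)$ or $\sum_if_j(\xi_i^-)$ with $f_j$ $\Lambda$-smooth. We require $|\phi(0)|+\sum_j|\partial_j\phi|+\sum_{j,l}|\partial_j\partial_l\phi|\le\Lambda$ everywhere.

By (12), observables satisfy $|F|\le\Lambda^C$ w.o.p.

**Proposition 6.** *Let $v_i=g(\xi_i)F$, where $g$ is $\Lambda$-smooth and $F$ is a $\Lambda$-observable. Then $|\mathbb E\,\mathcal Dv|\le\Lambda^C\varepsilon$. The same holds with the two edges exchanged.*

*Proof.* Put $[w]=|w|+1/|\operatorname{Im}w|$. Consider
$$z=2+w(\mathcal AN)^{-2/3},\qquad z'=\pm\big(2+w'(\mathcal AN)^{-2/3}\big),\qquad [w],[w']\le\Lambda .$$
A prime denotes evaluation at $z'$. The lower half-plane is handled by conjugation. Each estimate below with a factor $\Lambda^C$ is trivial if $\Lambda>N^{1/100}$, so in proving it we assume $\Lambda\le N^{1/100}$. By (10) and Lemma 3, w.o.p., at all such points,
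$$|\sigma|+|\Delta|\le\Lambda^CN^{-1/3},\qquad \Phi+U\le\Lambda^CN^{-2/3},\qquad \|G\|_{\rm HS}\le\Lambda^CN^{2/3}.\tag{13}$$

*Step 1: traces.* Let $\Psi_\pm$ be the value of $(\sqrt q(1-u^2))^{-1/2}\Psi$ at $u=\pm q^{-1/2}$. Direct calculation gives
$$\Psi_\pm\Psi_\pm^{\mathsf T}=d\alpha+\text{const}\cdot(H\mp2),\qquad \Psi_\pm M\Psi_\pm^{\mathsf T}=\text{const}\cdot(H\mp2).$$
Near the edge $\pm2$ we have $u=\pm q^{-1/2}+O(|\sigma|)$. So (1) and (13) give
$$\|T+\Psi_\pm^{\mathsf T}G\Psi_\pm\|_{\rm HS}+\|(H\mp2)G\|_{\rm HS}\le\Lambda^CN^{1/2}.$$
The trace of a product of two or more matrices is bounded by the product of their Hilbert–Schmidt norms. Consequently
$$\mathcal R=\alpha^2N^{-2}\operatorname{tr}G^2+O(\Lambda^CN^{-5/6}),\tag{14}$$
and, for $z'$ near $2$,
$$\operatorname{tr}(TT'^2+TMT'^2M)=-(d\alpha)^3\operatorname{tr}(GG'^2)+O(\Lambda^CN^{11/6}).\tag{15}$$

For $z'$ near $-2$, the matrices $\Psi_+\Psi_-^{\mathsf T}$ and $\Psi_+M\Psi_-^{\mathsf T}$ are affine in $H$. The main terms on both sides of (15) are then $O(\|GG'\|_{\rm HS}\|G'\|_{\rm HS})$. This is $O(\Lambda^CN^{4/3})$, because $GG'=(G-G')/(z-z')$. So (15) holds in this case too.

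*Step 2: the effect of a switching.* For admissible pairs, (4) and (5) give
$$\tilde m'-m'=-\frac2{n\alpha}\Big[(T'^2)_{xy}+(T'^2)_{\bar x\bar y}-(T'^2)_{x\bar x}-(T'^2)_{y\bar y}\Big]+O(\zeta'\Phi').$$
Multiply by $T_{xy}$ and average. The last two terms in the bracket drop out because the rows of $T$ sum to zero. By (15),
$$\langle T_{xy}(\tilde m'-m')\rangle=2\alpha^2N^{-3}\operatorname{tr}(GG'^2)+O(\Lambda^CN^{-7/6}).$$
Thus $F=\sum_i(\xi_i^\pm-w')^{-1}=\pm N(\mathcal AN)^{-2/3}m'$ satisfies
$$|\tilde F-F|\le\Lambda^CN^{-1/3},\qquad \langle T_{xy}(\tilde F-F)\rangle=-\frac{2\alpha^2}{N^2}\sum_{i\ge2}\frac{\partial F/\partial\lambda_i}{\lambda_i-z}+O(\Lambda^CN^{-5/6}).\tag{16}$$

For a $\Lambda$-smooth $f$, the Helffer–Sjöstrand formula gives $f(y)=\int(y-w)^{-1}d\nu_f(w)$. Here $\pi\nu_f$ is $\bar\partial$ of a compactly supported almost analytic extension of $f$. The measure $\nu_f$ annihilates polynomials in $w$. It is supported in $|\operatorname{Re}w|\le\Lambda$, $|\operatorname{Im}w|\le1$, and has density $O(\Lambda|\operatorname{Im}w|^{k_0-1})$.

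Integrate (16), with $\Lambda+[w']$ in place of $\Lambda$, against $\nu_f(dw')$. For $k_0$ large this proves (16) for $F=\sum_if(\xi_i^\pm)$. Taylor's formula extends (16) to all $\Lambda$-observables, since the remainder contributes at most $\Lambda^CN^{-2/3}\langle|T_{xy}|\rangle\le\Lambda^{C}N^{-1}$.

*Step 3: the loop equation.* Insert (13), (14) and (16) into Proposition 4:
$$\mathbb E\Big[\Big(P+\frac{\operatorname{tr}G^2}{N^2}\Big)F-\frac2{N^2}\sum_{i\ge2}\frac{\partial F/\partial\lambda_i}{\lambda_i-z}\Big]=O(\Lambda^C\varepsilon N^{-2/3}).\tag{17}$$
Since $m_d(z)=m_d(2)+\mathcal A\sigma/2+O(|\sigma|^2)$, we have
$$P=(m-m_d(2))^2-\mathcal A^2(z-2)+O(\Lambda^C/N).$$
With $S=\sum_i(\xi_i-w)^{-1}$, equation (17) becomes
$$\mathbb E\Big[\big((S+c_N)^2-w+\partial_wS\big)F-2\sum_i\frac{\partial_iF}{\xi_i-w}\Big]=O(\Lambda^C\varepsilon).$$
The bracket equals $-2\mathcal Dv^w+(c_N^2-w)F$, where $v_i^w=F/(\xi_i-w)$. Replace $\Lambda$ by $\Lambda+[w]$ and integrate against $\nu_g$. The polynomial $c_N^2-w$ disappears, and the claim follows.

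The same calculation gives (17) for $z$ near $-2$. That equation is invariant under $(\lambda,z)\mapsto(-\lambda,-z)$, which gives the statement for the other edge. ∎

For the GOE, take $\xi_i=N^{2/3}(\mu_i-2)$ and $c_N=N^{1/3}$. Ordinary integration by parts gives $\mathbb E\,\mathcal Dv=\frac12N^{-1/3}\,\mathbb E\sum_i\xi_iv_i$. So Proposition 6 holds for the GOE as well.

## 6. Monotone comparison

Lemmas 7–9 use only rigidity and Proposition 6, so they apply to both the graph and the GOE. We compare the top $K$ points of either model with the same reference measure on $\mathbb R^K$. Put
$$L=K^9,\qquad t=K^{-1/4},\qquad \delta_0=K^{-C_1},\qquad \delta=K^{-C_2}.$$
We choose $C_1$ large, then $C_2$ much larger, and finally $\kappa$ small. Exponents $C$ are independent of all three choices. In particular, every error $(K/\delta)^C\varepsilon$ below is at most $1/K$.

### 6.1 Distant points

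Let $g_j=-(3\pi j/2)^{2/3}$ and $c_*=\int_0^Ldj/|g_j|\asymp K^3$. W.o.p.,
$$|\xi_j-g_j|\le K^{1/20}j^{-1/3}\quad(j\le L),\qquad \sum_{j>L}\frac1{y-\xi_j}-c_N=-c_*+O(K^{-2})\quad(|y|\le2K).\tag{18}$$

To see this, let $\bar g_j=(\mathcal AN)^{2/3}(\gamma_{j+1}-2)$ for real $j\in[0,N]$. Then
$$|\bar g_j|\asymp j^{2/3},\qquad \bar g_j=g_j\big(1+O((j/N)^{2/3})\big),\qquad c_N=\int_0^N\frac{dj}{|\bar g_j|}.$$
Estimate (12) gives the first claim. It also gives $|\xi_j-\bar g_j|\le K$ for all $j$. Replacing $y-\xi_j$ by $|\bar g_j|$ in the sum therefore costs $O(K\sum_{j>L}j^{-4/3})=O(K^{-2})$. Replacing the sum by an integral costs $O(L^{-2/3})$. This proves the second claim. For the GOE, use semicircle quantiles and $\mathcal A=1$.

### 6.2 Small gaps

Let $\mathsf g=\min_{i\le K}(\xi_i-\xi_{i+1})$.

**Lemma 7.** $\mathbb E(\mathsf g+\delta)^{-3/2}\lesssim L^5$.

*Proof.* Let $h(r)=r(r^2+\delta^2)^{-3/4}$. Let $0\le\varphi\le1$ be a smooth $1$-Lipschitz cutoff, equal to $1$ on $[-K,K]$ and supported in $[-2K,2K]$. Put
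$$\varphi_i=\varphi(\xi_i),\qquad h_{ij}=h(\xi_i-\xi_j),\qquad v_i=\sum_j\varphi_i\varphi_jh_{ij}.$$
Truncate $h$ smoothly outside $[-4K,4K]$ and apply Fourier inversion. This writes $v$ as a rapidly convergent integral of fields covered by Proposition 6. So $|\mathbb E\,\mathcal Dv|\le(K/\delta)^C\varepsilon\le1$.

We now bound $\mathcal Dv$ from below. By continuity we may assume the points are distinct. By (18), the points $j>L$ and the term with $c_N$ together contribute $O(L\sum|v_i|)$. All indices below are at most $L$. Put
$$r_{ij}=\big((\xi_i-\xi_j)^2+\delta^2\big)^{1/2}\le L,\qquad \Sigma=\sum_{i\ne j}\varphi_i\varphi_j\,r_{ij}^{-3/2}.$$
We have $h'(r)+h(r)/r\ge\frac12(r^2+\delta^2)^{-3/4}$. So the terms involving two points contribute at least $\frac12\Sigma-\sum_{i\ne j}\varphi_i|h_{ij}|$.

A triple $i<j<l$, with gaps $r=\xi_i-\xi_j$ and $r'=\xi_j-\xi_l$, contributes
$$\varphi_i\varphi_l\,h(r+r')\Big(\frac1r+\frac1{r'}\Big)-\varphi_i\varphi_j\frac{rh(r)}{r'(r+r')}-\varphi_j\varphi_l\frac{r'h(r')}{r(r+r')}.$$
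Since $rh(r)$ increases on $r>0$, this is at least
$$h_{il}\Big(\varphi_i\frac{\varphi_l-\varphi_j}{r'}+\varphi_l\frac{\varphi_i-\varphi_j}r\Big)\ge-(\varphi_i+\varphi_l)h_{il}.$$
Altogether, $\mathcal Dv\ge\frac12\Sigma-CL\sum_{i\ne j}\varphi_i|h_{ij}|$.

Now use $\varphi_i\le\sqrt{\varphi_i\varphi_j}+r_{ij}$, the bound $|h_{ij}|\le r_{ij}^{-1/2}$, and the AM–GM inequality. They give $\mathcal Dv\ge\frac14\Sigma-O(L^5)$. Finally, $\Sigma\ge(\mathsf g+\delta)^{-3/2}$ by (18). ∎

### 6.3 The reference measure

Fix a smooth nonincreasing $\psi_1$ with $\psi_1(r)=2$ for $r\le0$ and $\psi_1(r)=1/r$ for $r\ge1$. Let $\psi(r)=\psi_1(r/\delta_0)/\delta_0$. Define a drift on $\mathbb R^K$ by
$$\beta_i(y)=\sum_{i<j\le K}\psi(y_i-y_j)-\sum_{j<i}\psi(y_j-y_i)+\sum_{K<j\le L}\psi(y_i-g_j)-c_*-K^{-3}y_i .$$
Its Jacobian is symmetric, has nonnegative off-diagonal entries, and has row sums at most $-K^{-3}$. So $\beta=\nabla\log\nu$ for a strongly log-concave probability density $\nu$. This density is the same for the graph and the GOE.

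**Lemma 8.** *Let $f:\mathbb R^K\to[0,1]$ be smooth and nondecreasing in each coordinate, with partial derivatives of orders $1,2,3$ bounded by $K$. There is a function $F$ with*
$$\sum_i(\partial_i^2+\beta_i\partial_i)F=\nu(f)-f,\qquad 0\le\partial_iF\le K^C,$$
*whose second and third derivatives are bounded by $(K/\delta_0)^C$.*

*Proof.* Let $Y_r$ solve $dY_r=\beta(Y_r)\,dr+\sqrt2\,dB_r$ with $Y_0=y$, where $B$ is a Brownian motion. Its invariant law is $\nu$. The matrix $Z_r=\partial Y_r/\partial y$ solves $\dot Z=\nabla\beta(Y)Z$. So it has nonnegative entries and row sums at most $e^{-r/K^3}$.

Differentiate this equation twice more and use Duhamel's formula. The second and third derivatives of $Y_r$ in $y$ are then bounded by $(K/\delta_0)^Ce^{-r/K^3}$. Hence $F(y)=\int_0^\infty(\mathbb Ef(Y_r)-\nu(f))\,dr$ has the stated properties. ∎

Ordered eigenvalues are not observables, so we smooth them. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi(r)+\chi(1-r)=1$. For $|E|\le K$ and $j\le K$, put
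$$f_E(y)=\chi\Big(\frac12+\frac{y-E}\delta\Big)\chi(2K-y),\qquad \mathcal N(E)=\sum_if_E(\xi_i),$$
$$\hat\xi_j=-K+\int_{-K}^K\chi\big(\mathcal N(E)-j+1\big)\,dE .$$
On the event (18) these have three properties.

* We have $|\hat\xi_j-\xi_j|\le\delta$. Indeed, the integrand is $1$ for $E\le\xi_j-\delta/2$ and $0$ for $E\ge\xi_j+\delta/2$.
* If $\mathsf g>\delta$, then $\hat\xi_j=\xi_j$ in a neighbourhood of the configuration. This follows from the symmetry of $\chi\circ\chi$.
* We have $|\partial_i\hat\xi_j|\lesssim1$, $|\partial_i^2\hat\xi_j|\lesssim1/\delta$ and $|\partial_i\hat\xi_j-\partial_l\hat\xi_j|\lesssim|\xi_i-\xi_l|/\delta$. These follow from $\partial_i\hat\xi_j=\int f_E'(\xi_i)\chi'(\mathcal N(E)-j+1)\,dE$.

Define $\hat\xi^-$ in the same way from $\xi^-$. Functions on $\mathbb R^K$ are evaluated at the first $K$ points, and $\xi\pm t$ means that every coordinate is shifted.

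**Lemma 9.** *Let $f$ and $f_1$ be as in Lemma 8, and let $W=1$ or $W=f_1(\hat\xi^-)$. Then*
$$\mathbb E[Wf(\xi-t)]-O(1/K)\le\nu(f)\,\mathbb EW\le\mathbb E[Wf(\xi+t)]+O(1/K).$$

*Proof.* For $i\le K$ define the regularized force
$$\mathsf b_i=\sum_{i<j\le L}\psi(\xi_i-\xi_j)-\sum_{j<i}\psi(\xi_j-\xi_i)+\sum_{j>L}\frac1{\xi_i-\xi_j}-c_N .$$
Take $F$ from Lemma 8, and put
$$\mathcal E_\pm=W\sum_{i\le K}\big(\partial_i^2F(\xi\pm t)+\mathsf b_i\,\partial_iF(\xi\pm t)\big).$$

We first show that $\mathbb E\,\mathcal E_\pm=O(1/K)$. Use the field
$$v_i=W\,\partial_i\big[F(\hat\xi\pm t)\big]=\int_{-K}^Kf_E'(\xi_i)\;W\sum_{j\le K}\partial_jF(\hat\xi\pm t)\,\chi'(\mathcal N(E)-j+1)\,dE .$$
Approximate all integrals over $E$ by Riemann sums. Proposition 6 then applies with $\Lambda=(K/\delta)^C$, and gives $|\mathbb E\,\mathcal Dv|\le1/K$. Note that $\partial_iW=0$ whenever $|\xi_i|\le2K$.

Compare $\mathcal Dv$ with $\mathcal E_\pm$ on the event (18).

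* If $\mathsf g>\delta_0$, they are equal.
* If $\delta<\mathsf g\le\delta_0$, they differ only through the replacement of $1/r$ by $\psi(r)$. The difference is at most $K^C/\mathsf g$.
* If $\mathsf g\le\delta$, both are bounded by $K^C/\delta+(K/\delta_0)^C$.

By Lemma 7,
$$\mathbb E|\mathcal Dv-\mathcal E_\pm|\le K^C\delta_0^{1/2}+(K/\delta_0)^C\delta^{3/2}.$$
This is $O(1/K)$ by the choice of $C_1$ and $C_2$. So $\mathbb E\,\mathcal E_\pm=O(1/K)$.

Next, (18) gives
$$\beta_i(\xi-t)-\mathsf b_i=\sum_{K<j\le L}\big[\psi(\xi_i-t-g_j)-\psi(\xi_i-\xi_j)\big]+O(K^{-2}).$$
For these $j$ we have $|\xi_j-g_j|\le t/2$, so every summand is nonnegative. Since $\xi_i-\xi_{2K}\asymp K^{2/3}$, the summand $j=2K$ is $\gtrsim tK^{-4/3}\gg K^{-2}$. The same argument applies to the opposite shift. Thus w.o.p.
$$\beta_i(\xi+t)\le\mathsf b_i\le\beta_i(\xi-t).$$
Since $W\ge0$ and $\partial_iF\ge0$, Lemma 8 gives
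$$\mathcal E_-\le W\big(\nu(f)-f(\xi-t)\big),\qquad \mathcal E_+\ge W\big(\nu(f)-f(\xi+t)\big).$$
Take expectations. ∎

### 6.4 Proof of part (b)

For $s\in\mathbb R^k$, write $y\ge s$ if $y_i\ge s_i$ for all $i\le k$. The function $f_s(y)=\prod_{i\le k}\chi((y_i-s_i)/t)$ satisfies the hypotheses of Lemma 8, and
$$\mathbf 1\{y\ge s+t\}\le f_s(y)\le\mathbf 1\{y\ge s\}.$$
Apply Lemma 9 to $f_{s-2t}$ and $f_{s+t}$, once for the graph and once for the GOE with $W=1$. Eliminating $\nu$ gives
$$\mathsf F_N(s+3t)\,\mathbb EW-O(1/K)\le\mathbb E\big[W\mathbf 1\{\xi^+\ge s\}\big]\le\mathsf F_N(s-3t)\,\mathbb EW+O(1/K).$$

The functions $\mathsf F_N$ are Lipschitz, uniformly in $N$. Indeed, the ordered GOE eigenvalues have a log-concave density, so by Prékopa's theorem each $N^{2/3}(\mu_i-2)$ has one. A log-concave density on $\mathbb R$ is bounded by a constant divided by its standard deviation. That standard deviation is bounded below, by Input B. Therefore, uniformly in $s$,
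$$\mathbb E\big[W\mathbf 1\{\xi^+\ge s\}\big]=\mathsf F_N(s)\,\mathbb EW+O(t).\tag{19}$$

Taking $W=1$ gives $\mathbb P(\xi^+\ge s)=\mathsf F_N(s)+O(t)$. The same holds for $\xi^-$.

Now take $W=f_{s'}(\hat\xi^-)$. W.o.p. it lies between $\mathbf 1\{\xi^-\ge s'+2t\}$ and $\mathbf 1\{\xi^-\ge s'-t\}$. The result for $\xi^-$ therefore gives $\mathbb E|W-\mathbf 1\{\xi^-\ge s'\}|=O(t)$. By (19),
$$\mathbb P(\xi^+\ge s,\ \xi^-\ge s')=\mathsf F_N(s)\,\mathsf F_N(s')+O(t).$$
Removing the conditioning on $\Omega$ costs $O(N^{-1/2})$. This proves (b) with $\mathfrak a=\kappa/4$. The Ramanujan statement follows from the case $k=1$ and the continuity of $\mathrm{TW}_1$. ∎
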